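# Pinning of mean curvature flow in a weak random medium with zero mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a hypersurface in $\mathbb R^{d+1}$ that moves by its mean curvature, a constant driving force $F$, and a centred Gaussian force of small amplitude $\varepsilon$. For $d=2,3$ we show that a flat interface is pinned whenever $F\le c\,\varepsilon^{4/(4-d)}$, the order predicted by the theory of collective pinning. For surfaces in $\mathbb R^3$ we also show that no barrier exists, not even one with overhangs or holes, once $F\ge C\varepsilon^2\log^3(1/\varepsilon)$. This identifies the exponent of the critical force in the physical dimension.

The stationary supersolution is obtained by minimizing an energy with an artificial counterforce, which is afterwards removed. The upper bound follows by sliding a connected family of subsolutions.

**2020 Mathematics Subject Classification.** 35R60, 53E10, 60K35, 74N20.

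**Key words and phrases.** Forced mean curvature flow, pinning, Larkin length, random environment, viscosity supersolutions.

## 1 Introduction

We study an interface in $\mathbb R^{d+1}$ whose normal velocity is
$$V=-H+\varepsilon f(z)+F. \tag{1}$$
Here $H$ is the mean curvature, $F$ is an exterior driving force, and $f$ is a time-independent random field with zero mean. Initially the interface bounds the half-space $\{y<0\}$, where $z=(x,y)\in\mathbb R^d\times\mathbb R$. Linearizing (1) for graphs gives the quenched Edwards–Wilkinson equation.

For periodic media, the existence of a critical force below which the interface is pinned was shown in [8]. For Poisson obstacles that only inhibit the motion, pinning was proved in [7], both for (1) and for its linearization. In the plane, the order of the critical force for such obstacles was found in [3]. Ballistic motion and homogenization are treated in [10, 11].

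Random media with zero mean were considered by Dondl, Jesenko and Scheutzow [9], for curves and for the linearized equation. In their continuum model the obstacles are so small that a supersolution can avoid all those of the wrong sign. We know of no published result on pinning for (1) in a random medium with zero mean.

Here the medium is weak and acts everywhere, so pinning has to be a collective effect. Its size was predicted by Larkin and Ovchinnikov [14], and for interfaces by Bruinsma and Aeppli [2]. A flat piece of diameter $r$ feels an average force of order $\varepsilon r^{-d/2}$, while bending it by one unit requires a force $r^{-2}$. For $d<4$ the two balance at the *Larkin length*
$$\ell=\varepsilon^{-2/(4-d)},$$
and the critical force $F_c$ should be of order $\ell^{-2}$. Our goal is to prove that, for a Gaussian field $f$ and small $\varepsilon$,
$$c\,\varepsilon^2\le F_c\le C\varepsilon^2\log^3(1/\varepsilon)\quad\text{in }\mathbb R^3,\qquad\qquad F_c\ge c\,\varepsilon^4\quad\text{in }\mathbb R^4 .$$
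These are Theorems 2.6 and 3.3. We do not remove the logarithm, and we do not prove the matching upper bound in $\mathbb R^4$.

The idea for the lower bound is as follows. At a sparse set of *traps*, the medium has a thin inhibiting layer that supports a small bowl-shaped supersolution. We delete this layer and put a much larger artificial braking force inside the bowl. The modified medium is inhibiting on average, so an energy minimizer in a large ball sags. Wherever the minimizer feels a brake, the small bowl passes beneath it, and taking the minimum of the two yields a supersolution for the true medium. The main work is to show that the minimizer is flat enough at the traps for this to succeed.

Several tools come from earlier work. Combining shear invariance with concentration of the ground state energy is the method of [4, 5] for harmonic surfaces on a lattice. Our medium is not shear invariant, so we use bending and isotropy instead. The regularity argument follows the schemes of De Giorgi and Campanato; see [16] for related estimates on minimizing curves in a random field. Joining local supersolutions by Lipschitz percolation is due to [6, 7].

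## 2 Pinning

### 2.1 Setting

Let $d\in\{2,3\}$ and let $W$ be white noise on $\mathbb R^{d+1}$. Let $\kappa\ge0$ be smooth, radial and supported in the unit ball, with $\int\kappa=1$. We set $f=\kappa*W$.

As in [7, 9], we express pinning through stationary barriers. An open set $\Omega$ is *blocking* if
$$H_U(z)\ge\varepsilon f(z)+F$$
for every open $U\subset\Omega$ and every $z\in\partial U\setminus\Omega$ near which $U$ has $C^2$ boundary. Balls have positive $H$. This says that $\Omega$ is a stationary viscosity supersolution of (1). Let $F_c$ be the supremum of those $F$ for which, with positive probability, some blocking set contains $\{y<0\}$ and lies below the graph of a locally bounded function.

Write $\mathcal Mv=\operatorname{div}(\nabla v/\sqrt{1+|\nabla v|^2})$. We call a continuous function a *supersolution* if at every point it is touched from above by a $C^2$ function $v$ with $\mathcal Mv+\varepsilon f(x,v)+F\le0$ there. Locally finite minima of supersolutions are supersolutions. The open subgraph of a supersolution on $\mathbb R^d$ is blocking.

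**Rescaling.** In the rest of Section 2 we measure $x$ in units of $\ell$ and forces in units of $\ell^{-2}$. Heights are not rescaled, and the word *slope* always refers to the original units. The driving force becomes $F'=\ell^2F$. Since $\varepsilon^2\ell^{4-d}=1$, the random force becomes
$$g=\kappa_\ell*W,\qquad \kappa_\ell(x,y)=\ell^d\kappa(\ell x,y),$$
where $W$ now denotes the rescaled white noise. We keep the symbol $\mathcal M$ for the rescaled operator.

Fix a smooth radial function $A$ that equals $\sqrt{1+|p|^2}-1$ near $p=0$ and whose Hessian is uniformly close to the identity. On a ball $B\subset \mathbb R^d$, and for smooth $P$, put
$$\mathcal E(v)=\int_B\Big(\ell^2A(\nabla v/\ell)-\int_0^{v}g(x,y)\,dy\Big)dx,\qquad \mathcal E_P(v)=\mathcal E(v)+\int_B v\,\Delta P .$$
Both functionals satisfy
$$\mathcal E(u\wedge v)+\mathcal E(u\vee v)=\mathcal E(u)+\mathcal E(v). \tag{2}$$

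The *tube* $(B_r,P,T)$ consists of all $v\in H^1(B_r)$ with $|v-P|\le T$. We only use tubes with
$$\varepsilon^{-1/4}/\ell\le r\le\lambda,\qquad \varepsilon^{1/8}\le T\le\lambda,\qquad r|\nabla P|+r^2|D^2P|\le\lambda\ \text{ on }B_{2r}.$$
Here $\lambda$ is an arbitrary constant. The amplitude $\varepsilon$ is always chosen last, after $\lambda$ and all other parameters.

**Slope bounds.** With probability $1-o(1)$ as $\varepsilon\to0$, we have $|f|\le\varepsilon^{-1/10}$ on a given tube. On this event, let $v$ minimize $\mathcal E$ in the tube, with boundary values $P$ and an additional force of size $O(r^{-2})$. In the original units, the Lewy–Stampacchia inequality [13] gives
$$|\operatorname{div}\nabla A(\nabla v)|=O\big(\varepsilon^{9/10}+(r\ell)^{-2}\big).$$
The interior and boundary $W^{2,4}$ estimates [12] on a scale $\varrho\le r\ell$ then bound the slope by $O(1/\varrho+\varepsilon^{9/10}\varrho)$. Hence
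$$\text{the slope of $v$ is }O(\varepsilon^{1/4}),\text{ and it is }O(\varepsilon^{9/20})\text{ if }r\ge1. \tag{3}$$
We call a function *tame* if its slope is at most $\varepsilon^{2/5}$. For all these functions, $A$ agrees with the area integrand.

### 2.2 Test surfaces

Given a tube $(B_r,P,T)$ and $\tau\in\mathbb R$, a *test surface* is a minimizer of $\mathcal E_P(v)-\tau\int v$ in the tube, with $v=P$ on $\partial B_r$. We write $\langle v\rangle_{B'}$ for the average of $v$ over $B'$.

**Lemma 2.1.** *Let $\eta,\beta\in(0,1)$ and $|\tau|\le\eta T/r^2$, and let $B'\subset B_r$ be a ball of radius $\beta r$. With probability at least $1-4\exp(-cT^3r^{d-4})$, where $c=c(\eta,\beta)>0$, every test surface $s$ satisfies*
$$|\langle s-P\rangle_{B'}|\le4\eta T .$$

*Proof.* The reflection $g(x,y)\mapsto-g(x,-y)$ preserves the law of the medium, so it suffices to prove the upper bound. Centre $B=B_r$ at the origin and put
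$$t=\frac{\eta T}{r^2},\qquad Q=P+\eta T+\frac{3\eta T}{2d}\Big(1-\frac{|x|^2}{r^2}\Big).$$
Then $\Delta Q=\Delta P-3t$ and $\eta T\le Q-P\le2\eta T$ on $B$.

*Step 1: bending.* In this step we use the original units. In these, $|\nabla Q|^2+|D^2Q|=O(\vartheta)$, where $\vartheta=(r\ell)^{-2}\le\varepsilon^{1/2}$. Let
$$\Psi(x,y)=(x-y\nabla Q(x),\;y+Q(x)).$$
The matrix $D\Psi$ is the identity plus an antisymmetric matrix of size $O(\vartheta^{1/2})$ plus $O(\vartheta)$. So on the $2$-neighbourhood of $B\times[-T,T]$, the map $\Psi$ changes distances by a factor $1+O(\vartheta)$, and its Jacobian is $J=1+O(\vartheta)$.

On this neighbourhood, $\tilde W(h)=W((hJ^{-1/2})\circ\Psi^{-1})$ is a white noise. Let $\tilde f=\kappa*\tilde W$. We have $f(\Psi z)=\tilde W(\kappa(\Psi z-\Psi\,\cdot)J^{1/2})$ and $\kappa$ is radial. Therefore
$$\mathbb E\,|J(z)f(\Psi z)-\tilde f(z)|=O(\vartheta). \tag{4}$$

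Let $v$ vanish on $\partial B$, satisfy $|v|\le T$, and have slope $O(\varepsilon^{1/4})$. The map $x\mapsto x-v\nabla Q$ is a small Lipschitz perturbation of the identity and fixes $\partial B$. Thus $\Psi$ takes the graph of $v$ to the graph of a function $\Psi v$ on $B$, with
$$\Psi v=Q\ \text{ on }\partial B,\qquad \Psi v=Q+v+O(\varepsilon^{1/2}).$$
This correspondence and its inverse preserve order and slope bounds of size $O(\varepsilon^{1/4})$. The induced metric of the new graph is
$$\delta_{ij}+\partial_iv\,\partial_jv+\partial_iQ\,\partial_jQ-2v\,\partial_{ij}Q+O(\varepsilon^{1/2}\vartheta),$$
so its area element is
$$\sqrt{1+|\nabla v|^2}+\tfrac12|\nabla Q|^2-v\,\Delta Q+O(\varepsilon^{1/2}\vartheta).$$
We combine this with (4) and return to the rescaled units. If $\tilde{\mathcal E}$ is the energy in the medium $\tilde f$, then
$$|\mathcal E_Q(\Psi v)-\tilde{\mathcal E}(v)-a_0|\le e,\qquad \mathbb Ee=O(\varepsilon^{1/2}r^{d-2}), \tag{5}$$
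where the random variables $a_0$ and $e$ do not depend on $v$.

*Step 2: the mean.* Let $\tilde s$ be the smallest minimizer of $\tilde{\mathcal E}$ in the tube $(B,0,T)$ with zero boundary values. It exists by (2). The reflection exchanges the smallest and the largest minimizer, so $\mathbb E\tilde s(x)\le0$.

Let $s_1$ be the largest minimizer of $\mathcal E_P(v)-\tau\int v-t\int_{B'}v$ in the class defining the test surfaces. We work on the event of probability $1-o(1)$ on which (3) holds for $\tilde s$ and $s_1$. Put $b=\Psi\tilde s$.

Since $Q\ge P+\eta T$, the function $s_1\wedge b$ is a competitor for $s_1$. For the same reason, $s_1\vee b$ is the image under $\Psi$ of a competitor for $\tilde s$. The functional minimized by $s_1$ is $\mathcal E_Q(v)+\int(3t-\tau-t1_{B'})v$, and the coefficient of $v$ is at least $t$. By (2) and (5),
$$t\int(s_1-b)_+\le\mathcal E_Q(s_1\wedge b)-\mathcal E_Q(s_1)=\mathcal E_Q(b)-\mathcal E_Q(s_1\vee b)\le2e .$$
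Since $T^2\ge\varepsilon^{1/4}$, we have $\mathbb Ee/(t|B'|)=o(T)$. The exceptional event also contributes only $o(T)$ to the expectations. Hence
$$\mathbb E\langle s_1-P\rangle_{B'}\le2\eta T+o(T)\le3\eta T .$$

*Step 3: concentration.* For $i=0,1$, let $m_i$ be the minimum over the same class of
$$\mathcal E_P(v)-\mathcal E_P(P)-\tau\int v-it\int_{B'}(v-P).$$
Every test surface $s$ satisfies
$$t\int_{B'}(s-P)\le m_0-m_1\le t\int_{B'}(s_1-P).$$
Each $m_i$ is an infimum of constants plus variables $W(h)$ with $\|h\|_2^2\le|B|T$. By Gaussian concentration [17], $m_0-m_1$ exceeds its mean by $t|B'|\eta T$ with probability at most $2\exp(-cT^3r^{d-4})$. Together with Step 2, this proves the lemma. ∎

### 2.3 Flatness

Consider a tube $(B_r,P,T)$ with $r,T\ge1$. We call a tame $u$ in this tube an *$\alpha$-minimizer* if
$$\mathcal E_P(u)\le\mathcal E_P(v)+\alpha T^2r'^{\,d-2}(r'/r)^{1/10} \tag{6}$$
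for every ball $B'\subset B_r$ of radius $r'$ and every $v$ in the tube with $v-u\in H^1_0(B')$. The next result holds for all $\alpha$-minimizers at once, whatever their boundary values.

**Proposition 2.2.** *There are constants $\gamma,\theta,\alpha,c,C>0$, depending only on $d$ and $\kappa$, with the following property. There is an event of probability at least $1-C\exp(-cT^3r^{d-4})$, determined by $W$ within distance $1$ of the tube $(B_r,P,10T)$, on which $w=u-P$ satisfies the following for every $\alpha$-minimizer $u$.*

*(a) If $D(x)=\operatorname{dist}(x,\partial B_r)$ and $\varrho\le D(x)/10$, then $\operatorname{osc}_{B_\varrho(x)}w\le CT(\varrho/D(x))^\gamma$.*

*(b) If $|w|\le T/4$, then there is an affine function $a$ with $|\nabla a|\le CT/r$ and $|w-a|\le\theta^{3/2}T/8$ on $B_{\theta r}$.*

*Proof.* We will choose $\gamma\le1/20$, $\theta$, $\beta$ and $\alpha$ small, in this order.

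*Step 1: a family of tests.* For each $j\ge0$ with $r'=2^{-j}r\ge\varepsilon^{-1/4}/\ell$, consider:

- the balls $B'\subset B_r$ of radius $r'$ centred on a grid of mesh $r'/100$ through the centre of $B_r$;
- the intervals $[m-\omega,m+\omega]\subset[-T,T]$ with $\omega\ge T2^{-j\gamma}/2$ and endpoints on a grid that contains the multiples of $T/4$ and has mesh between $\beta T2^{-j\gamma}/2$ and $\beta T2^{-j\gamma}$.

Note that $2^{-j}\ge\varepsilon^2$, so $\omega\ge\varepsilon^{1/8}$.

There is a finite set $\mathcal P_\beta$ of harmonic polynomials, with values in $[0,6]$ on the unit ball, that has the following property. If $b$ maps the unit sphere to $[0,1]$ and varies by at most $\zeta$ over distances $\beta$, then $b\le p\le b+2\zeta+\beta$ on the sphere for some $p\in\mathcal P_\beta$. To see this, mollify $b$ on the scale $\beta$, approximate the resulting equicontinuous family by finitely many harmonic polynomials, and add suitable constants.

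We apply Lemma 2.1 with $\eta=\beta$ to all tubes $(B',P+m\pm\omega p,\omega)$. Here $p\in\mathcal P_\beta$ is rescaled to $B'$, and $\tau=\pm\beta\omega/r'^2$. The averages are taken over a fixed finite cover of $\frac12B'$ by balls of radius $\beta r'/2$.

At level $j$ there are at most $C_\beta2^{j(d+1)}$ tests. Each fails with probability at most $4\exp(-cT^3r^{d-4}2^{j(1-3\gamma)})$. Summing over $j$ gives the stated probability. From now on, assume that all tests succeed.

*Step 2: comparison with harmonic functions.* Suppose that $w(B')\subset[m-\omega,m+\omega]$, and that $w$ varies by at most $\omega'$ over distances $\beta r'$ in $\overline{B'}$. Let $H^+$ and $H^-$ be harmonic in $B'$ with boundary values $w\vee m$ and $w\wedge m$. We claim that
$$H^--3\omega'-C\beta\omega\le w\le H^++3\omega'+C\beta\omega\qquad\text{on }\tfrac12B'. \tag{7}$$

Choose $p\in\mathcal P_\beta$ for $b=(w-m)_+/\omega$. Let $s$ be a test surface for $(B',P+m+\omega p,\omega)$ with $\tau=\beta\omega/r'^2$. Since $p\ge0$, the function $u\vee s$ is a competitor for $s$, and $u\wedge s$ lies in the tube of $u$. Since $p$ is harmonic, (2) and (6) give
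$$\tau\int_{B'}(u-s)_+\le\mathcal E_P(u\vee s)-\mathcal E_P(s)=\mathcal E_P(u)-\mathcal E_P(u\wedge s)\le4\alpha\omega^2r'^{\,d-2}.$$
For small $\alpha$, it follows that $\langle u-s\rangle_{B''}\le\beta\omega$ for every ball $B''$ of the cover. Thus
$$\langle w\rangle_{B''}\le m+\omega\langle p\rangle_{B''}+5\beta\omega\le\langle H^+\rangle_{B''}+2\omega'+6\beta\omega .$$
On $B''$, the function $w$ varies by at most $\omega'$ and $H^+$ by at most $C\beta\omega$. This gives the upper bound in (7). The lower bound is symmetric.

*Step 3: proof of (a).* Let $N$ be the smallest constant with which (a) holds. It is finite because $u$ is Lipschitz. Suppose that $N\ge20$, and take $(x,\varrho)$ attaining $N$ up to a factor $1-\beta$.

Then $\varrho<D(x)/100$, since $|w|\le T$. Also $\varrho\ge\varepsilon^{-1/4}/\ell$. Indeed, at that radius tameness bounds the oscillation by $C\varepsilon^{3/20}\ll\varepsilon^{2\gamma}$, and this bound decreases linearly with the radius.

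Choose $B'$ from our family with $B_\varrho(x)\subset\frac12B'$ and $B'\subset B_{5\varrho}(x)$. Put $O=NT(5\varrho/D(x))^\gamma$. Then $w(B')$ lies in an interval of our family with $2\omega\le(1+\beta)O$, and we may take $\omega'=\beta^\gamma O$.

One of the sets $\{w\le m\}$ and $\{w\ge m\}$ covers half of $\partial B'$. In the first case $H^+\le m+(1-c_d)\omega$ on $\frac12B'$, by the Poisson formula. The second case is symmetric. So (7) bounds the oscillation on $\frac12B'$ by $(1-c_d/2+C\beta^\gamma)O$, which means that
$$1-\beta\le5^\gamma(1-c_d/2+C\beta^\gamma).$$
This is false for small $\gamma$ and $\beta$. Hence $N<20$.

*Step 4: proof of (b).* Apply (7) on $B_{r/2}$ with $\omega=T/2$. Use $m=-T/4$ for the upper bound and $m=T/4$ for the lower bound. In both cases the harmonic function is the extension $H$ of $w|_{\partial B_{r/2}}$. By (a), $|w-H|\le C\beta^\gamma T$ on $B_{r/4}$.

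Let $a$ be the first order Taylor polynomial of $H$ at the centre. Then $|w-a|\le C(\theta^2+\beta^\gamma)T$ on $B_{\theta r}$, which proves (b). ∎

A tame test surface with $|\tau|r^2/T$ small is an $\alpha$-minimizer. So (3), Lemma 2.1 and part (a) give the following.

**Corollary 2.3.** *For each $\eta>0$ there are $\eta',c,C>0$ such that the following holds for $r,T\ge1$ and $|\tau|\le\eta'T/r^2$. With probability at least $1-C\exp(-cT^3r^{d-4})-o(1)$, every test surface $s$ is tame and satisfies $|s-P|\le\eta T$ on $B_{(1-\eta)r}$.*

### 2.4 Localization

We will choose $k$ large, then $\delta$ small, and then $R$ large. Define $\Lambda$ by
$$\Lambda^{-(d+1)}=\delta/R .$$
The *sites* are the points $z_j=(x_j,y_j)$ of $\Lambda\mathbb Z^{d+1}$ in $B_{R/2}\times[-2R,2R]$. To each site we attach the box
$$I_j=B_1(x_j)\times[y_j+k,\,y_j+2k].$$

Fix a site $j$ and a constant $M_0$, which may depend on $k$. We call a force *permitted at $j$* if it is a sum of the following terms:

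- a constant in $[0,M_0\delta/R]$;
- a force bounded by $k$ and supported in $I_j$;
- for each other site, a force bounded by $M_0$ and supported within distance $M_0$ of that site.

**Lemma 2.4.** *There is $C_*$, depending only on $d$ and $\kappa$, such that the following holds for large $k$, small $\delta$ and large $R$. There are an event $\mathcal G_j$ of probability at least $3/4$, determined by $W$ within distance $\Lambda/10$ of $z_j$, and an event $\mathcal G_j'$ of probability at least $1-\exp(-\Lambda^{1/4})$, with this property on $\mathcal G_j\cap\mathcal G_j'$.*

*Let $u$ be tame on $B_{R/4}(x_j)$, with $|u-y_j|\le R/4000$. Suppose that, for some force $\varphi$ permitted at $j$, it minimizes $\mathcal E(v)-\int\!\int_0^v\varphi\,dy\,dx$ among all $v$ with the same boundary values and $|v-u|\le R/100$. If the graph of $u$ meets $I_j$, then*
$$u\le y_j+C_*k\qquad\text{on }B_3(x_j).$$

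*Proof.* Let
$$T(r)=C_0k\,r^{9/10}+\tfrac1{100}\,r^{3/2}R^{-1/2}.$$
Then $T(\theta r)\ge\theta^{3/2}T(r)$. Moreover, the sum of $T(r)/r$ over the radii $r=\theta^iR/4\ge3$ is at most $C(C_0k+1)$. Along these radii we construct affine functions $a_r$ with
$$|u-a_r|\le T(r)/4\ \text{ on }B_r(x_j),\qquad|\nabla a_r|\le C_1k. \tag{8}$$
Here $C_1$ depends only on $C_0$, $d$ and $\kappa$. We start with $a_{R/4}=y_j$.

Given (8), we check that $u$ is an $\alpha$-minimizer in the tube $(B_r(x_j),a_r,T(r))$. It suffices to bound the integral of $|\varphi|$ over the part of the tube above a ball of radius $r'$ by the error term in (6). There are three contributions.

- The constant force contributes $CM_0\delta\,T(r)\,r'^d/R$. This is small enough for small $\delta$, because $T(r)\ge r^2/(100R)$.
- The box $I_j$ contributes at most $Ck^2\min(r',1)^d$. This is small enough if $C_0$ is a large constant independent of $k$.
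- The tube lies within distance $Ckr$ of $z_j$, so it meets other sites only if $kr\ge c\Lambda$. They contribute at most
$$C_{k,M_0}\,(1+r'/\Lambda)^d\,(r/\Lambda)\,\min(r',1)^d .$$
For $r'\le\Lambda$ this is small enough when $\Lambda$ is large, since $T(r)\ge r^{9/10}$. For $r'\ge\Lambda$ it is at most $C_{k,M_0}\delta rr'^d/R$. This is small enough when $\delta$ is small, since $T(r)^2\ge10^{-4}r^3/R$.

Proposition 2.2(b) now gives an affine approximation on $B_{\theta r}(x_j)$ with error $T(\theta r)/8$. We round it to an element $a_{\theta r}$ of a deterministic net, at the cost of a further error $T(\theta r)/8$. The gradient changes by at most $CT(r)/r$, so (8) propagates.

Since the graph meets $I_j$, we have $|a_r(x_j)-y_j|\le CT(r)$. Hence a net with $Cr^d$ elements suffices at radius $r$. The required events at that radius fail with probability at most $Cr^d\exp(-ck^3r^{7/10})$. Let $\mathcal G_j$ collect the radii $r\le\Lambda^{1/2}$ and $\mathcal G'_j$ the others. At the last radius, which lies in $[3,3/\theta)$, the estimate (8) gives the claim. ∎

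The exponent $9/10$ must exceed $(4-d)/3$ for the probabilities to be summable, and it must be below $1$ for the gradients to be summable. This is where $d\ge2$ is needed.

### 2.5 Inside a trap

Let $K=(C_*+1)k$, and let $\eta$ be a small constant independent of $k$. Choose a smooth radial function $p\ge0$ such that:

- $p=0$ on $B_1$ and $p\ge2$ on $\partial B_2$;
- $0\le\Delta p\le C/\eta$, and $\Delta p$ is supported in $\{1\le|x|\le1+\eta\}$;
- $p\le C_2\eta$ on this annulus.

Define a thin layer and its smoothed indicator by
$$Z=\{1-\eta\le|x|\le1+2\eta\}\times\{|y|\le(C_2+2)\eta K\},\qquad\chi_j=\kappa_\ell*1_{z_j+Z}.$$
Then $\int\chi_j=|Z|\le C\eta^2K$.

Let $\xi_j=W(1_{z_j+Z})/|Z|$, and let the $\xi_j'$ be independent copies of these variables. Then
$$W^j=W+(\xi_j'-\xi_j)1_{z_j+Z}$$
is a white noise independent of $\xi_j$. Its force is $g^j=g+(\xi_j'-\xi_j)\chi_j$.

In the medium $W^j$, let $s_j$ be a test surface for the tube $(B_3(x_j),\,y_j+Kp(\cdot-x_j),\,K)$, with $\tau=\eta'K/9$. Put $M=K\sup\Delta p$. We call the site $j$ a *trap* if:

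1. the event $\mathcal G_j$ and the event of Corollary 2.3 for $s_j$ both hold for $W^j$;
2. $M\le\xi_j'-\xi_j\le2M$.

For large $k$, condition 1 has probability at least $1/2$. Since $\xi_j$ is a Gaussian variable independent of $W^j$, a site is a trap with probability at least $2p_0$, where $p_0=p_0(k)>0$ does not depend on $\delta$, $R$ or $\varepsilon$. Different sites are independent.

At a trap, $s_j$ does not touch the walls of its tube over $B_{5/2}(x_j)$. There it solves
$$\mathcal Ms_j+g^j-K\Delta p(\cdot-x_j)+\tau=0 .$$
If $\eta K\ge1$, then $\chi_j=1$ on the graph of $s_j$ wherever $\Delta p(\cdot-x_j)\ne0$. By condition 2, $s_j$ is therefore a supersolution *for the true medium $g$* whenever $F'\le\tau$. For small $\eta$ it also satisfies
$$s_j<y_j+k\ \text{ on }\overline{B_1(x_j)},\qquad s_j>y_j+C_*k\ \text{ on }\partial B_2(x_j). \tag{9}$$

Choose a smooth *brake* $\psi_j$, supported in $I_j$, with $0\le\psi_j\le k$ and $\int\psi_j\ge k^2|B_1|/2$. We modify the medium by the force
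$$\varphi=\sum_{\text{traps }j}\big((\xi_j'-\xi_j)\chi_j-\psi_j\big).$$
Put $\mu=k^2|B_1|/4$. Since $2M|Z|\le C\eta K^2$, we can fix $\eta$ so that $2M|Z|\le\mu$. Then every term of $\varphi$ has integral in $[-4\mu,-\mu]$. So the brake outweighs the deleted layer.

This fixes $\eta$ and $k$. We take $M_0\ge4\mu$ large enough to bound the size and the support of each term of $\varphi$.

### 2.6 A large bowl

**Proposition 2.5.** *There are $c_1>0$ and $\eta_1\in(0,1/4)$ such that, for $F'=c_1/(2R)$, the following holds with probability tending to $1$ as first $\varepsilon\to0$ and then $R\to\infty$. There is a supersolution $v\ge-R$ on $B_{(1-\eta_1)R}$, continuous up to the boundary, with*
$$v\le-2c_1R\ \text{ on }B_{R/2},\qquad v\ge-c_1R\ \text{ on }\partial B_{(1-\eta_1)R}.$$

*Proof.* In this proof, $o(\cdot)$ refers to convergence in probability in the stated order of limits.

Let $\pi$ be smooth, radial and radially nonincreasing, with $\pi(x)=|x|^{-d}-1$ for $|x|\ge1/3$. Then $\Delta\pi\ge1$ for $1/3\le|x|\le1$. Let $C_\pi=\sup|\Delta\pi|$, and put
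$$c_1=\frac{p_0\mu\delta}{C_\pi+2},\qquad P_0(x)=-c_1R\,\pi(x/R).$$
Let $u$ minimize
$$\mathcal E(v)-\int\!\!\int_0^v(F'+\varphi)\,dy\,dx$$
in the tube $(B_R,P_0,R)$, with boundary values $P_0$.

By (3), $u$ is tame. For small $\delta$ it is an $\alpha$-minimizer, by the count in the proof of Lemma 2.4 and the bound $|\Delta P_0|+F'\le C_k\delta/R$. By Proposition 2.2(a), the functions $u(R\,\cdot)/R$ are thus equicontinuous on compact subsets of $B_1$.

Let $E$ be a set of the form $\{v_1<y<v_2\}$, where $v_1,v_2$ have this equicontinuity and are bounded by $2R$. We claim that
$$\frac{p_0\mu\delta}R\,\big|E\cap\{|x|<R/2\}\big|-o(R^d)\ \le\ -\int_E\varphi\ \le\ \frac{4\mu\delta}R|E|+o(R^d). \tag{10}$$
To see this, divide space into cubes of side $\zeta R$. By the law of large numbers, traps have density at least $p_0\delta/R$ in each cube contained in $B_{R/2}\times[-2R,2R]$. Sites have density $\delta/R$. The cubes meeting the two graphs or the boundary of this cylinder occupy a fraction of its volume that tends to $0$ with $\zeta$. This proves (10).

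*Upper bound on $u$.* Let $s$ be a test surface for $(B_R,P_0,R)$ with $\tau=0$. By Corollary 2.3, $s=P_0+o(R)$ away from the boundary. Comparing $u$ with $u\wedge s$, and $s$ with $u\vee s$, gives
$$-\int_{\{s<y<u\}}\varphi\le\int(\Delta P_0+F')(u-s)_+ .$$
We have $\Delta P_0+F'\le(C_\pi+1)c_1/R$ on $B_{R/3}$, and $\Delta P_0+F'\le-c_1/(2R)$ elsewhere. By (10) and the choice of $c_1$, it follows that $\int(u-s)_+=o(R^{d+1})$. Equicontinuity gives $u\le P_0+o(R)$ away from the boundary.

*Lower bound on $u$.* Put $\delta_1=4\mu\delta+C_\pi c_1$ and $P=P_0-\delta_1R(1-|x|^2/R^2)$. Let $s$ now be a test surface for $(B_R,P,R)$ with $\tau=0$. Since $P\le P_0$, we may compare $u$ with $u\vee s$, and $s$ with $u\wedge s$. This gives
$$\int\Delta P\,(s-u)_+\le-\int_{\{u<y<s\}}\varphi .$$
Here $\Delta P\ge(4\mu\delta+\delta_1)/R$. By (10) and equicontinuity, $u\ge P-o(R)$ away from the boundary.

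Choose $\eta_1$ so small that $P\ge-c_1R/2$ on $\partial B_{(1-\eta_1)R}$. Since $\pi(x)\ge3$ for $|x|\le1/2$, the function $u$ has the required values on $B_{R/2}$ and on the rim. For small $\delta$ we also have $|u|\le R/10^4$ on $B_{(1-\eta_1)R}$. In particular, $u$ does not touch the walls there, and it is a classical solution of
$$\mathcal Mu+g+F'=-\varphi. \tag{11}$$

*Removing the brakes.* With probability tending to $1$, the event $\mathcal G_j'$ holds for $W^j$ at all sites $j$. Let $j$ be a trap such that the graph of $u$ meets $I_j$. The total force $g+F'+\varphi$ equals $g^j$ plus a force permitted at $j$. So Lemma 2.4, applied to $W^j$, gives $u\le y_j+C_*k$ on $B_3(x_j)$.

For each such $j$, replace $u$ by its minimum with $s_j$ on $B_2(x_j)$, and call the result $v$. By (9), $v$ is continuous, and it lies strictly below $u$ wherever $u$ feels a brake. At all other points $\varphi\ge0$ on the graph of $u$, so $u$ is a supersolution there by (11). Each $s_j$ is a supersolution, because $F'\le\tau$ for large $R$. Hence $v$ is a supersolution with the stated bounds. ∎

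### 2.7 Percolation

We use two known results.

- A finitely dependent site percolation with a given range dominates an independent one of any prescribed density $p<1$, provided each site is open with probability close enough to $1$ [15].
- For independent site percolation on $\mathbb Z^{d+1}$ with $p$ close to $1$, there is almost surely a map $\phi:\mathbb Z^d\to\mathbb N$ such that all sites $(i,\phi(i))$ are open and $|\phi(i)-\phi(i')|\le1$ for neighbours $i,i'$ [6].

To $(i,n)\in\mathbb Z^d\times\mathbb Z$ associate the point
$$\Big(\frac{R}{2\sqrt d}\,i,\ \ 3R+\frac{c_1R}{4d}\,n\Big).$$
Call $(i,n)$ open if the construction of Proposition 2.5, translated to this point, succeeds. Each construction uses its own auxiliary variables $\xi'$.

This percolation is finitely dependent, with a range that does not depend on $R$ or $\varepsilon$. We fix $R$ so large that both results above apply for all small $\varepsilon$.

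### 2.8 Putting it together

**Theorem 2.6.** *Let $d\in\{2,3\}$. There are $c,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and*
$$F\le c\,\varepsilon^{4/(4-d)},$$
*there is almost surely a stationary supersolution $v:\mathbb R^d\to(0,\infty)$ of (1).*

*Proof.* Let $v_i$ be the bowl at the open site $(i,\phi(i))$, and let $v$ be the pointwise minimum of the $v_i$. The inner balls of radius $R/2$ cover $\mathbb R^d$, and all the bowls are positive.

A point on the rim of $v_i$ lies in the inner ball of some $v_{i'}$ with $|i-i'|_1\le3d$. The reference heights of these two bowls differ by less than $c_1R$. So $v_{i'}<v_i$ at this point, by Proposition 2.5.

Thus no rim contributes to the minimum, and $v$ is a supersolution for the force $F=c_1\ell^{-2}/(2R)$. It is then also a supersolution for every smaller force. ∎

## 3 An upper bound on the pinned force

Let $d=2$. We return to the original units and put
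$$L=\log\frac1\varepsilon,\qquad\rho=\frac{c_0}{\varepsilon L},\qquad\sigma=C_3\,\varepsilon L^2,\qquad h=\frac{\rho\sigma}{10}.$$
The constant $c_0$ will be small and $C_3$ large. Note that $h$ is of order $L$. Let $D$ be the closed disc of radius $2\rho$, and let
$$\mathcal K=\{v\in C(D):\ \operatorname{Lip}v\le\sigma,\ |v|\le10h\}.$$

### 3.1 The force on a Lipschitz graph

**Lemma 3.1.** *Let $\psi$ be supported in a disc of radius $r\in[1,\rho]$, with $|\psi|\le r^{-2}$. For small $\varepsilon$, with probability at least $1-Ce^{-L^2}$,*
$$\sup_{v\in\mathcal K}\Big|\int_D\psi(x)f(x,v(x))\,dx\Big|\le CL(\sigma+1/r).$$
*The constant $C$ does not depend on $c_0$ or $C_3$.*

*Proof.* Denote the integral by $X_v$. Since $f$ is smooth and has finite range,
$$\operatorname{Var}X_v\le Cr^{-2},\qquad\operatorname{Var}(X_v-X_{v'})\le Cr^{-2}\|v-v'\|_\infty^2,$$
where the norm is taken on the disc. For $t\le1$, the restrictions of $\mathcal K$ to this disc have a $t$-net whose cardinality $N(t)$ satisfies
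$$\log N(t)\le C(\sigma r/t)^2+C\log(L/t).$$
Dudley's chaining bound [17] shows that the expected maximum of $|X_v|$ over an $\varepsilon^2$-net is at most
$$\frac Cr\Big(\sqrt{\log N(1)}+\int_{\varepsilon^2}^1\sqrt{\log N(t)}\,dt\Big)\le C\sigma L+\frac{CL}r .$$
By Gaussian concentration, the maximum exceeds its mean by $CL/r$ with probability at most $e^{-L^2}$. With the same failure probability, $|f|+|\nabla f|\le CL$ on $D\times[-10h,10h]$. Passing from the net to all of $\mathcal K$ then costs only $C\varepsilon^2L$. ∎

### 3.2 A family of caps

We use Browder's theorem [1]. If $\mathcal K$ is a compact convex subset of a Banach space and $S:[a,b]\times\mathcal K\to\mathcal K$ is continuous, then $\{(w,v):S(w,v)=v\}$ contains a connected set that projects onto $[a,b]$.

**Lemma 3.2.** *There is $C$ such that the following holds for small $\varepsilon$ and $F\ge C\varepsilon^2L^3$, with probability at least $1-e^{-L^2/2}$. There is a connected set of pairs $(w,v)\in[-3h,-h/2]\times\mathcal K$ that projects onto $[-3h,-h/2]$, and whose elements satisfy $v\in C^2(B_\rho)$ and*
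$$\big|v-w-h(1-|x|^2/\rho^2)\big|\le h/10\ \text{ on }D,\qquad\mathcal Mv+\varepsilon f(x,v)+F>0\ \text{ on }B_\rho .$$

*Proof.* Let $\Gamma$ be the function $\frac1{2\pi}\log(\rho/|x|)$, smoothly cut off between the radii $\rho/4$ and $\rho/2$. Then $-\Delta\Gamma$ equals the Dirac mass minus a function $\psi$ with $|\psi|\le C\rho^{-2}$. For $v\in\mathcal K$, put
$$G_v=\varepsilon f(x,v(x))1_D(x),\qquad S(w,v)=w+h(1-|x|^2/\rho^2)+\Gamma*G_v .$$

Split $\Gamma$ and $\nabla\Gamma$ into a part supported in the unit disc and parts supported in dyadic annuli. Apply Lemma 3.1 to each annular part and to $\psi$, centred at the points of a grid of mesh $\varepsilon^{10}$. The bound $|f|\le CL$ controls the inner parts and the passage from the grid to all of $D$. Summing over the annuli gives, uniformly in $v\in\mathcal K$,
$$|\nabla\Gamma*G_v|\le C\varepsilon L(\rho\sigma+L),\qquad|\Gamma*G_v|\le C\varepsilon L(\rho^2\sigma+\rho),\qquad|\psi*G_v|\le C\varepsilon L(\sigma+1/\rho).$$
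For small $c_0$ and large $C_3$, the first bound is at most $\sigma/2$ and the second is at most $h/10$. The paraboloid has slope at most $2\sigma/5$ on $D$. So $S$ maps into $\mathcal K$, and Browder's theorem applies.

On $B_\rho$, every fixed point satisfies
$$\Delta v+\varepsilon f(x,v)=-4h/\rho^2+\psi*G_v\ge-C\varepsilon^2L^3 .$$
Since $|G_v|+|\nabla G_v|\le C\varepsilon L$ on $D$, we also have $v\in C^2(B_\rho)$ and $|D^2v|\le C\varepsilon L^2$ there. Therefore $|\mathcal Mv-\Delta v|\le C\sigma^2\varepsilon L^2=o(\varepsilon^2)$, which completes the proof. ∎

### 3.3 Sliding

**Theorem 3.3.** *Let $d=2$. There are $C,\varepsilon_0>0$ such that the following holds almost surely for $\varepsilon\le\varepsilon_0$ and*
$$F\ge C\varepsilon^2\log^3(1/\varepsilon).$$
*Every blocking set that contains $\{y<0\}$ contains points $(0,y)$ with arbitrarily large $y$.*

*Proof.* Let $\Omega$ be blocking, and suppose that it contains an open ball of radius $t\ge\rho^2$. Choose coordinates with origin at a point of its boundary and with the $y$-axis pointing outwards. The ball then contains $\{|x|\le\rho,\ -10h\le y<-1\}$.

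Suppose that the event of Lemma 3.2 holds in these coordinates. For $(w,v)$ in the connected set, let
$$E_v=\{|x|\le\rho,\ -10h\le y\le v(x)\}.$$
The bottom and the side of $E_v$ always lie in the ball. For $w=-3h$, all of $E_v$ does.

The condition $E_v\subset\Omega$ is open, since $E_v$ is compact. It is also closed. Indeed, in a limit the interior of $E_v$ still lies in $\Omega$. A point of $E_v\setminus\Omega$ would then lie on the graph of $v$ over $B_\rho$. The blocking property would give $\mathcal Mv+\varepsilon f+F\le0$ there, contrary to Lemma 3.2.

So $E_v\subset\Omega$ throughout the connected set. Taking $w=-h/2$, we find that
$$\{|x|\le\rho/2,\ -10h\le y\le2\}\subset\Omega .$$
If this holds for a net of directions of angular mesh $\rho/(4t)$, then $\Omega$ contains the concentric ball of radius $t+1$.

Call $z\in\rho^2\mathbb Z^3$ open if Lemma 3.2 holds for all these directions and all radii $t=\rho^2,\rho^2+1,\dots$ up to $2\rho^2$, for balls centred at $z$. The medium is isotropic, and the number of conditions is polynomial in $1/\varepsilon$. Hence $z$ is open with probability tending to $1$. The range of dependence is bounded in lattice units.

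If $z$ is open and $B_{\rho^2}(z)\subset\Omega$, then $\Omega$ contains the balls of radius $\rho^2$ around all neighbours of $z$. By [15], the open sites dominate a supercritical independent percolation. Its infinite cluster is unique. By ergodicity, this cluster contains infinitely many sites on each half of the $y$-axis. Starting from one of them in $\{y\le-\rho^2\}$ proves the theorem. ∎

**Corollary 3.4.** *For surfaces in $\mathbb R^3$ and small $\varepsilon$,*
$$c\,\varepsilon^2\le F_c\le C\varepsilon^2\log^3(1/\varepsilon).$$
*In particular, $\log F_c/\log\varepsilon\to2$ as $\varepsilon\to0$.*

**Remark 3.5.** We expect the lower bound of Theorem 2.6 to be sharp in both dimensions. The logarithms in Theorem 3.3 arise from treating all Lipschitz graphs at once. For $d=3$ that approach loses a power of $\varepsilon$, so a matching upper bound there needs a finer argument.
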